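\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\title{Sylow subgroups of profinite completions of hyperbolic 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every prime $p$, the profinite completions of the fundamental groups of all closed, orientable, hyperbolic $3$-manifolds have isomorphic Sylow $p$-subgroups, and we characterize the resulting pro-$p$ group by an extension property. The main ingredient is a relative virtual domination theorem for covers of degree prime to $p$.
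\end{abstract}

\section{Introduction}

The profinite completion $\wh{\pi_1M}$ carries a great deal of information about a closed hyperbolic $3$-manifold $M$. It detects that $M$ is hyperbolic \cite{WZa}, and it determines $M$ among hyperbolic manifolds, up to finite ambiguity by work of Liu \cite{Liu} and exactly by a recent preprint of Xu \cite{Xu}. As for a finite group, one of the first things to ask about its internal structure is what its Sylow subgroups are.

Wilton and Zalesskii began this Sylow theory by classifying the \emph{finitely generated} pro-$p$ subgroups of the completion of any compact, orientable $3$-manifold group \cite{WZb}. In the closed hyperbolic case these subgroups are free \cite[Theorem F]{WZa}. Other classes of finitely generated subgroups have been studied since; see \cite{LZ} and its references. A Sylow subgroup, however, is infinitely generated and has cohomological dimension three, and these results do not describe it. We show that it does not depend on the manifold.

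\begin{theorem}\label{main}
For every prime $p$ there is a pro-$p$ group $\U_p$ with the following property. A closed, orientable $3$-manifold $M$ is hyperbolic if and only if the Sylow $p$-subgroups of $\wh{\pi_1M}$ are isomorphic to $\U_p$.
\end{theorem}

So the Sylow subgroups remember that $M$ is hyperbolic and forget everything else, including its volume and its commensurability class. The group $\U_p$ is the limit of any \emph{generic} tower of $3$-manifolds, in the sense of Definition \ref{generic}. The closest precedent that we know is two-dimensional: Labute classified Demushkin groups of countable rank, and so determined the Sylow subgroups of the absolute Galois groups of $p$-adic fields \cite{Lab}. No such classification is available in dimension three, and our proof is topological.

\begin{corollary}\label{consequences}
Let $M$ be a closed, orientable, hyperbolic $3$-manifold.
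\begin{enumerate}
\item[(i)] A pro-$p$ group, finitely generated or not, embeds in $\wh{\pi_1M}$ if and only if it embeds in $\U_p$.
\item[(ii)] Every open subgroup of $\U_p$ is isomorphic to $\U_p$.
\item[(iii)] Every class in $H^2(M;\F_p)$ becomes a cup product of two one-dimensional classes in some cover of degree prime to $p$.
\end{enumerate}
\end{corollary}

Theorem \ref{main} is deduced from the following result, which is of independent interest.

\begin{theorem}\label{domination}
Let $M$ be a closed, oriented, hyperbolic $3$-manifold and $\varphi:\pi_1M\to A$ a homomorphism to a finite group. Let $N$ be a closed, oriented $3$-manifold and $f:N\to M$ a map of degree prime to $p$. Then there are a connected finite cover $q:M'\to M$ and a map $g:M'\to N$, both of degree prime to $p$, such that $\varphi f_*g_*$ and $\varphi q_*$ agree up to conjugation in $A$.
\end{theorem}

Sun \cite{Sun} and Liu--Sun \cite{LS} proved that $M$ has a finite cover that maps onto any given closed, oriented $3$-manifold, with degree two and one respectively. Their cover comes from subgroup separability, so its degree is not controlled, and their map bears no relation to the covering map. Theorem \ref{domination} supplies both kinds of control. We borrow their idea of imitating a $2$-cell by a nearly geodesic surface, and we rely on the work of Kahn--Markovi\'c \cite{KM}, Liu--Markovi\'c \cite{LM} and Agol \cite{Agol}.

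The strategy is as follows. We use the covers given by separability only as building blocks. A block of degree divisible by $p$ can be spliced into another cover along a quasi-Fuchsian surface without changing the degree modulo $p$. Proposition \ref{block} shows that such a block can imitate a prescribed cobordism. Starting from a cover that maps to $M\vee N$, we use these blocks to cut the target open along a Haken hierarchy of $M$, one surface at a time, until only $N$ is left. Theorem \ref{main} then follows by a back-and-forth argument, in the tradition of Iwasawa \cite{Iwa} and of projective Fra\"iss\'e limits \cite{IS}. Finite quotients of $3$-manifold groups, together with their fundamental classes, were studied from a different point of view by Sawin and Wood \cite{SW}.

We do not treat manifolds with cusps, and we do not give a presentation of $\U_p$.

\section{Preliminaries}

Throughout, $p$ is a prime. Until the end of Section \ref{covers}, $M=\Hyp^3/\Gamma$ is a closed, oriented, hyperbolic $3$-manifold with a fixed spin structure, which we pull back to its covers. We also fix an epimorphism $\varphi:\Gamma\to A$ onto a finite group, with kernel $\Gamma_A$, and write $\wt M=\Hyp^3/\Gamma_A$. The result of cutting a space $X$ along a two-sided surface $H$ is denoted by $X|H$.

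We use the following standard facts, for which \cite{AFW} is a convenient reference. By Agol's theorem \cite{Agol}, every finitely generated subgroup $L$ of $\Gamma$ is separable. Hence the closure $\ol L$ in $\wh\Gamma$ is the profinite completion of $L$, and any compact subset of $\Hyp^3/L$ embeds in an intermediate finite cover of $M$ \cite{Sco}. The group $\Gamma$ is good, so $H^*(\wh\Gamma;\F_p)=H^*(M;\F_p)$. By work of Thurston and Bonahon, a connected, two-sided, incompressible surface in $M$ is either quasi-Fuchsian, or its fundamental group is normal in $\Gamma$ with virtually cyclic quotient.

Let $M_1$ and $M_2$ be finite covers of $M$. Suppose that a closed, co-oriented surface $H$ is embedded in both, with the same map to $M$. Glue each side of $H$ in $M_1|H$ to the opposite side in $M_2|H$. The result is a cover of $M$ of degree $\deg M_1+\deg M_2$, which we call the \emph{splice} along $H$. It is connected if $M_2|H$ is connected and $H$ meets every component of $M_1$.

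A \emph{convex cocompact cover} $Q\to M$ is a finite disjoint union of covers $\Hyp^3/\Lambda$, where each $\Lambda\leq\Gamma$ is convex cocompact of infinite index. Adding the boundary at infinity gives a compact manifold $\ol Q$. We identify $\ol Q$ with a large compact core of $Q$ when we need a map to $M$. New convex cocompact covers will be made by removing pieces from old ones and regluing by isometries over $M$; these are instances of the Klein--Maskit combination theorems \cite[Chapter VII]{Mas}. We say that the new cover \emph{contains} a compact set $K\subset Q$ if the pieces removed are disjoint from $K$.

\begin{definition}
Let $Y$ be a complex equipped with a principal $A$-bundle $\wt Y\to Y$, and put
\[
E(Y)=(\wt M\times\wt Y)/A .
\]
Given a map $\nu:X\to M$, a \emph{$Y$-structure} on $X$ is a lift of $\nu$ to $E(Y)$. Equivalently, it is an $A$-equivariant map $\nu^*\wt M\to\wt Y$.
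\end{definition}

A $Y$-structure has an underlying map $X\to Y$. Since $E(Y)$ covers $M\times Y$, any homotopy of this map lifts to a homotopy of $Y$-structures.

We write $\Omega_*$ for spin bordism. Recall that $\Omega_1(\wt M)=H_1(\wt M;\Z)\oplus\Z/2$, where the second summand records whether a circle has the bounding spin structure. A framed curve in a cover of $M$ inherits a spin structure. Curves on $\partial\ol Q$ are framed by that surface, and closed geodesics with small rotation are framed by parallel transport.

Finally, we recall three results about good pants. See \cite[\S2]{KM} for feet and for the reduced complex Fenchel--Nielsen coordinates $\mathbf{hl}$ and $s$. Given $\epsilon$ and $R$, call an immersed surface with a pants decomposition \emph{good} if
\[
|\mathbf{hl}(C)-R/2|<\epsilon/R\quad\text{and}\quad |s(C)-1|<\epsilon/R^2
\]
for every cuff $C$ (the second condition applies to interior cuffs). Its \emph{model} is the Fuchsian surface with $\mathbf{hl}=R/2$ and $s=1$.

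\begin{theorem}[{\cite{LM,Sun}; see \cite[Theorems 2.2, 2.3 and \S2.4]{LS}}]\label{bounding}
Let $\epsilon$ be small enough, and $R$ large enough in terms of $\epsilon$. Let $\gamma$ be an oriented closed geodesic in $\wt M$, with complex length within $\epsilon/R$ of $R$, which is zero in $\Omega_1(\wt M)$. Then, for any unit normal vector $v$ to $\gamma$, there is a compact, connected, oriented, good surface in $\wt M$ with boundary $\gamma$ and with a foot within $\epsilon/R^2$ of $v$.
\end{theorem}

In \cite{LS} the hypothesis is that the canonical lift of $\gamma$, namely the parallel frame with one extra full rotation, is null-homologous in the frame bundle. This is the same condition, because a framed circle has the bounding spin structure exactly when its framing does not lift to a loop in the spin bundle.

The second result is \cite[Theorem 2.1]{KM}: there is $\epsilon_0>0$ such that, for large $R$, a closed surface with $|\mathbf{hl}-R/2|<\epsilon_0$ and $|s-1|<\epsilon_0/R$ on all cuffs has quasi-Fuchsian holonomy. Interpolating the coordinates linearly places a closed good surface at the point $1$ of a holomorphic family of quasi-Fuchsian groups, parametrized by a disc of radius $\epsilon_0R/\epsilon$ and centred at the model. By the $\lambda$-lemma,
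\begin{equation}\label{qc}
\begin{gathered}
\text{a closed good surface group is conjugate to its model}\\
\text{by a $(1+O(\epsilon/R))$-quasiconformal map.}
\end{gathered}
\end{equation}

The third is the \emph{connection principle} \cite[Theorem 2.4]{LS}. Given two orthonormal frames in $\wt M$ and $\delta>0$, for all large $L$ their base points are joined by a geodesic segment with the following properties, each up to an error of $\delta/L$: it has length $L$, it is tangent to the first vectors of both frames, and parallel transport along it takes one frame to the other.

\section{Attaching handles to convex cocompact covers}

In this section we attach $1$-handles, and substitutes for $2$-handles, to a convex cocompact cover $Q$. We fix a compact set $K\subset Q$. All the identifications below are the identity on $K$.

\begin{lemma}\label{one-handle}
Let $U$ be a spin manifold obtained from $\ol Q$ by attaching a $1$-handle, and let $\nu:U\to M$ extend the given map on $\ol Q$. Then there are a convex cocompact cover $Q'$ containing $K$ and a spin diffeomorphism $U\cong\ol{Q'}$ with the following property. Up to homotopy, the induced map $U\to M$ is obtained from $\nu$ by inserting a loop belonging to $[\Gamma_A,\Gamma_A]$ into the core of the handle.
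\end{lemma}

\begin{proof}
Choose small round discs in the two attaching discs, and lift them to discs $D_0,D_1$ in the sphere at infinity. Suppose that $g\in\Gamma$ maps the exterior of a round disc in $D_0$ onto a round disc in $D_1$. Removing the two corresponding half-spaces from $Q$ and gluing by $g$ attaches a $1$-handle. The homotopy class of its core in $M$ is recorded by $g$, and the class prescribed by $\nu$ corresponds to some $g_0\in\Gamma$.

The limit set of $[\Gamma_A,\Gamma_A]$ is the whole sphere. So this group contains elements $a,b$ whose attracting and repelling fixed points satisfy $a^+\in D_1$, $b^-\in D_0$ and $g_0b^+\neq a^-$. Take $g=a^ng_0b^n$ with $n$ large. Finally, if the spin structures on the handle disagree, change the identification by a full twist of the handle.
\end{proof}

\begin{lemma}\label{embed}
If $Q$ is connected, then $Q\to M$ factors through a finite cover of $M$, of degree divisible by $p$, in which $K$ embeds.
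\end{lemma}

\begin{proof}
Let $\Lambda=\pi_1Q$. Attaching a $1$-handle gives a subgroup $\Lambda*\Z$ of $\Gamma$. By separability, the epimorphism $\Lambda*\Z\to\Z/p$ that kills $\Lambda$ extends to a subgroup of finite index in $\Gamma$. Its kernel contains $\Lambda$ and has index divisible by $p$. Intersect it with a finite-index subgroup, containing $\Lambda$, for which $K$ embeds.
\end{proof}

Consider an element $\gamma\in\Gamma_A$ and a M\"obius coordinate $\zeta$ in which $\gamma$ is $\zeta\mapsto e^{R+i\sigma}\zeta$, where $|\sigma|\leq1\leq R$. Then $\gamma$ is the time-one map of the flow $(\zeta,t)\mapsto(e^{u(R+i\sigma)}\zeta,e^{uR}t)$ on the closed upper half-space minus $\{0,\infty\}$. For small $\theta>0$, let $T_\theta$ be the union of the flow lines through the points of the unit hemisphere at spherical distance at most $\theta$ from $(1,0)$. Let $T'_\theta$ be the closure of its complement, and let $S_\theta$ be the spiral sector in which $T_\theta$ meets the sphere at infinity. Thus $T_\theta/\gamma$ and $T'_\theta/\gamma$ are solid tori meeting along an annulus.

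\begin{lemma}\label{page}
For each small $\theta>0$ there is $\epsilon>0$ such that the following holds for all large $R$. Suppose that $|\sigma|<\epsilon/R$ and that the closed geodesic of $\gamma$ is zero in $\Omega_1(\wt M)$. Then there is a convex cocompact subgroup $\Lambda_F\leq\Gamma_A$, containing $\gamma$, such that $T'_\theta/\gamma$ embeds in the compactification $\ol Q_F$ of $\Hyp^3/\Lambda_F$. Moreover, the closure of its complement is a product $F\times I$ with frontier $\partial F\times I$, where $F$ is a compact, connected, oriented surface with one boundary component.
\end{lemma}

\begin{proof}
There is a constant $b=b(\theta)$ with the following property. If a closed set contains $0$ and $\infty$ and lies in $S_{\theta/2}\cup\{0,\infty\}$, then the nearest-point retraction to its convex hull maps $T'_\theta$ into the $b$-neighbourhood of the axis of $\gamma$. Indeed, the geodesic from $x\in T'_\theta$ to the point of the axis with the same Euclidean norm passes within a universal distance of the image of $x$; and where this geodesic is far from the axis, it is far from the convex hull of $S_{\theta/2}$.

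By Theorem \ref{bounding}, $\gamma$ bounds a good surface $F_+$ with a foot pointing almost exactly at $\zeta=1$. The reversed geodesic bounds a good surface $F_-$, whose foot we choose so that $S=F_+\cup F_-$ is a closed good surface.

We first widen the collar of $\gamma$. Put $w=2b+2$. In the model of $S$, an essential arc in a pair of pants from a cuff to itself has length at least $R/4$. So each of the finitely many arcs of length at most $2w$ that are orthogonal to $\gamma$ at both ends gives a non-backtracking path in the dual graph of the pants decomposition. Take the cover of $S$ induced by a finite cover of this graph with large girth. It is again good, and a lift of $\gamma$ has an embedded collar of width $w$ in its model. Cut along this lift, and take the component on the side corresponding to $F_+$. If it has a second boundary component, cap that off with a copy of $F_+$. We obtain a good surface $F$ with boundary $\gamma$, with the same foot as $F_+$, whose model has a boundary collar of width $w$.

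Let $\Lambda_F$ be the image of $\pi_1F$. Applying \eqref{qc} to $F\cup F_-$ gives a $\kappa$-quasiconformal map $h$, with $\kappa-1=O(\epsilon/R)$, conjugating the model of $F$ to $\Lambda_F$. Normalize the model so that its boundary element is $x\mapsto e^Rx$, its limit set lies in $[0,\infty]$, and $1$ is an endpoint of the cuff joined to the chosen foot by a seam. By the cosine rule for right-angled hexagons, this seam in $\wt M$ has complex length $d=2e^{-R/4}(1+O(\epsilon))$. The endpoints of the cuff are $\tanh(d/2)^{\pm1}$ times the position of the foot, so $\arg h(1)=O(\epsilon)$. Teichm\"uller's distortion theorem gives
\[
\Big|\log\frac{h(x)}{h(1)}-\log x\Big|=O\big((\kappa-1)(1+|\log|x||)\big)=O(\epsilon)
\]
for $e^{-R}\leq|x|\leq e^R$. By equivariance, if $\epsilon$ is small then $h$ maps the positive real axis into $S_{\theta/2}$ and the negative real axis into the complement of $S_\theta$.

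In particular, the limit set of $\Lambda_F$ lies in $S_{\theta/2}\cup\{0,\infty\}$. Since $\kappa$ is close to $1$, the collar shows that translates of the axis of $\gamma$ by elements of $\Lambda_F\smallsetminus\langle\gamma\rangle$ are more than $2b$ away from it. The nearest-point retraction is equivariant, so $T'_\theta/\gamma$ embeds in $\ol Q_F$. Finally, $h$ identifies $\ol Q_F$ with the compactification of the model, which is $F\times I$, and the annulus at infinity of $T'_\theta/\gamma$ has the image of the negative real axis as a core. This proves the last assertion.
\end{proof}

\begin{proposition}\label{two-handle}
Let $c\subset\partial\ol Q$ be a simple closed curve with a lift to $\wt M$ that is zero in $\Omega_1(\wt M)$. Then there is a convex cocompact cover $Q''$ containing $K$ such that
\[
\ol{Q''}=\ol Q\cup(F\times I).
\]
Here $F$ is a compact, connected, oriented surface with one boundary component, $F$ lifts to $\wt M$, and $\partial F\times I$ is identified with an annular neighbourhood of $c$.
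\end{proposition}

\begin{proof}
We first add bands to $c$ so that Lemma \ref{page} applies.

After an isotopy, $c$ is a $C^1$ curve made of $4k$ circular arcs $a_1,\ldots,a_{4k}$, where $a_i$ starts at $x_i$. We take the arcs so short that each lies in an embedded round disc bounding a half-space disjoint from $K$. Let $\zeta_i$ be a M\"obius coordinate in which $a_i=[0,\infty]$. Fix $\theta$ so small that the crescents $\{|\arg\zeta_i|<5\theta\}$ lie in these discs and are pairwise disjoint. Let $\epsilon$ be given by Lemma \ref{page}. We shall choose $\delta$ small and then $L$ large, and we put $\eta=\delta/L$. Implied constants do not depend on $\delta$ or $L$.

Pair $x_{4j+1}$ with $x_{4j+3}$, and $x_{4j+2}$ with $x_{4j+4}$. The lift of $c$ to $\wt M$ determines lifts of the $x_i$ to the sphere at infinity, up to the action of $\Gamma_A$. For each pair, choose coordinates $z,z'$ centred at such lifts, in which $c$ is tangent to the positive real axis. Apply the connection principle to suitable frames at height one above the two origins. It gives an element of $\Gamma_A$ which, in these coordinates, has the form
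\[
(z-z_0)(z'-z_0')=-e^{-L}(1+O(\eta)),\qquad z_0,z_0'=O(\eta).
\]
This element maps the exterior of a circle about $z_0$ to the interior of a circle about $z_0'$, both of radius about $e^{-L/2}$. Remove the corresponding half-spaces from $Q$ and glue. Doing this for every pair gives a convex cocompact cover $Q'$.

Because of the sign, the strand of $c$ arriving at one point of a pair is joined to the strand leaving the other. Therefore $\ol{Q'}=\ol Q\cup(F_0\times I)$, where $F_0$ is an oriented surface obtained from the annulus $c\times[0,1]$ by adding $2k$ bands along $c\times\{1\}$. By the choice of pairing, the outer boundary $c'$ of $F_0$ is connected. Since $F_0$ lifts to $\wt M$, the curve $c'$ is zero in $\Omega_1(\wt M)$. Let $\gamma\in\Gamma_A$ be its holonomy.

Perturb each $\zeta_i$ by $O(\eta)$ so that $0$ and $\infty$ are at the centres $z_0,z_0'$ of the relevant circles. The crescents $\{|\arg\zeta_i|<4\theta\}$ are still disjoint. Where $c'$ passes from $a_i$ to $a_j$, the coordinates are related by
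\[
(\zeta_i+\beta)(\zeta_j^{-1}+\beta')=\lambda e^L,
\]
with $\beta,\beta',\lambda^{\pm1}$ bounded and $\arg\lambda=O(\eta)$. Develop $c'$ into the sphere. These relations show that, in each coordinate $\zeta_i$, the repelling fixed point of $\gamma$ is $O(e^{-L})$ and the attracting one has reciprocal $O(e^{-L})$. Let $\zeta$ be a coordinate in which $\gamma$ is $\zeta\mapsto e^{R+i\sigma}\zeta$. On the annulus $e^{-3L/4}\leq|\zeta_i|\leq e^{3L/4}$, the ratio $\zeta/\zeta_i$ is constant up to a factor $1+O(e^{-L/4})$. Consecutive constants have ratio $\lambda e^L$, up to the same error. Hence
\[
R=4kL+O(1),\qquad\sigma=O(\eta),
\]
and, after rotating $\zeta$, we have $\arg\zeta-\arg\zeta_i=O(\eta)$ on these annuli over one period. Choose $\delta$ so that $|\sigma|<\epsilon/R$.

The planes along which we glued cut $T_\theta/\gamma$ into $4k$ pieces. By the estimate on arguments, the $i$th piece lies in the union of the half-spaces bounded by round discs in the $i$th crescent. These unions are disjoint from each other and from $K$. So $T_\theta/\gamma$ embeds in $\ol{Q'}$, misses $K$, and meets the boundary in an annular neighbourhood of $c'$. As a framed curve, $c'$ is homotopic to the closed geodesic of $\gamma$, which is therefore zero in $\Omega_1(\wt M)$.

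Now apply Lemma \ref{page}, and call the resulting surface $F_1$. Remove $T_\theta/\gamma$ from $\ol{Q'}$ and $T'_\theta/\gamma$ from $\ol Q_{F_1}$, and glue along the common frontier. The first removal does not change the topology, so the result is $\ol{Q'}$ with $F_1\times I$ attached along $c'$. Take $F=F_0\cup F_1$.
\end{proof}

\section{Covers of degree prime to $p$}\label{covers}

\subsection{An embedded surface}

We first need one surface along which to splice. The amalgam argument below is in the spirit of \cite[Lemma 11.2]{WZa}.

\begin{proposition}\label{surface}
Some connected cover of $M$ of degree prime to $p$ contains an embedded, two-sided, quasi-Fuchsian surface $\Sigma$ that lifts to $\wt M$.
\end{proposition}

\begin{proof}
We begin by ignoring the last condition. By \cite{KM}, $\Gamma$ has a quasi-Fuchsian surface subgroup. Let $\Lambda$ be the stabilizer of its limit set. Then $\Lambda$ is a closed surface group, possibly non-orientable, and $\Hyp^3/\Lambda$ contains an embedded, two-sided, quasi-Fuchsian surface. Let $\wt S$ be its preimage in $\Hyp^3$. Choose a Sylow $p$-subgroup $P$ of $\wh\Gamma$ that contains a Sylow $p$-subgroup of $\ol\Lambda$. We claim that
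\[
P\cap\ol\Lambda g\ol\Lambda=\emptyset\quad\text{for all }g\in\Gamma\smallsetminus\Lambda .
\]

Suppose that $t=\lambda g\mu\in P$, with $\lambda,\mu\in\ol\Lambda$. Then $P$ contains Sylow subgroups of $\ol\Lambda$ and $t\ol\Lambda t^{-1}$. So $P'=\lambda^{-1}P\lambda$ contains Sylow subgroups of $\ol\Lambda$ and $g\ol\Lambda g^{-1}$. The intersection $J=\Lambda\cap g\Lambda g^{-1}$ is finitely generated, and has infinite index in both groups because their limit sets are distinct Jordan curves.

By Gitik's combination theorem \cite[Theorem 1]{Git}, if $\Lambda_1\leq\Lambda$ and $\Lambda_2\leq g\Lambda g^{-1}$ contain $J$, and all their sufficiently short elements lie in $J$, then they generate $L=\Lambda_1*_J\Lambda_2$. By separability we may choose them of finite index, and with $b_1(\Lambda_i)$ greater than the rank of $J$. Then there are epimorphisms $\Lambda_i\to\Z$ killing $J$, and these define $\ol L\to\wh{\Z*\Z}$. The group $P'$ contains a Sylow subgroup of the closure of the normal core of $\Lambda_1$ in $\Lambda$, and similarly for $\Lambda_2$. So the image of $P'\cap\ol L$ meets both factors $\Z_p\leq\wh\Z$ non-trivially. For large $n$, its image in the completion of $\Z/p^n*\Z/p^n$ therefore contains non-trivial elements $a,b$ of the two factors. But $ab$ topologically generates a copy of $\wh\Z$, which is not pro-$p$. This proves the claim.

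Only finitely many double cosets $\Lambda g\Lambda\neq\Lambda$ have $g\wt S\cap\wt S\neq\emptyset$. By compactness, some open subgroup containing $P$ misses all of them. It defines a cover $M_1$, of degree prime to $p$, in which a finite cover of $\wt S/\Lambda$ embeds. Let $S\subset M_1$ be a component of this surface.

By \cite{KM} again, $\Gamma_A$ has a quasi-Fuchsian surface subgroup $\Lambda_0$. Let $\Sigma$ be a core surface of $\Hyp^3/\Lambda_0$. Using Lemma \ref{one-handle}, join $\Hyp^3/\pi_1S$ to $\Hyp^3/\Lambda_0$ by a handle, and join the two sides of $S$ by another. By Lemma \ref{embed}, $S$ and $\Sigma$ embed disjointly in a cover $M_2$ of degree divisible by $p$, with $M_2|S$ connected. The splice of $M_1$ and $M_2$ along $S$ is the required cover.
\end{proof}

\subsection{Inserting a cobordism}

Let $Y$ be a finite connected complex with a principal $A$-bundle, and let $N\subset Y$ be a subcomplex with $\wt N$ connected. Then $\wt Y$ is connected too. Let $Z$ be the union of $N$ and the $1$-skeleton of $Y$.

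\begin{definition}
A class in $\Omega_3(E(Y))$ is \emph{small} if it lies in the image of $\Omega_3(E(Z))$.
\end{definition}

By cellular approximation, a class is small exactly when it comes from $N$ together with some finite graph mapped to $Y$. In particular, the notion does not depend on the cell structure.

\begin{proposition}\label{block}
Let $M'$ be a finite cover of $M$, possibly disconnected. Let $H\subset M'$ be a closed, two-sided surface that meets every component of $M'$ and whose components are quasi-Fuchsian. Let $C$ be a compact spin $3$-manifold such that $M^\sharp=(M'|H)\cup_\partial C$ is a closed spin manifold, and let $\tau:M^\sharp\to E(Y)$ lift the covering map on $M'|H$.

Let $X$ be the closed manifold obtained from $C$ by identifying the two copies of $H$ in its boundary, and let $\nu:X\to M$ be the map induced by $\tau$. Suppose that $X$ has an $N$-structure $\tau_0$.

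Then there is a connected finite cover $M''$ of $M$, with $\deg M''\equiv\deg M'\pmod p$, which has a $Y$-structure whose class differs from $[M^\sharp,\tau]$ by a small class.
\end{proposition}

\begin{proof}
Together, $\tau$ and $\tau_0$ map $C$ to the connected space $(\wt M\times\wt Y\times\wt N)/A$. So, after forming connected sums, we may assume that $C$ is connected. Then $X$ has a handle decomposition
\[
X=U\cup(\text{$2$-handles})\cup B,\qquad U=(H\times I)\cup(\text{$1$-handles}),
\]
where $B$ is a ball and $U|H$ is connected. The collar $H\times I$ has the same spin structure as in $M'$. The union $V$ of $B$ and the $2$-handles is a handlebody. After homotopies away from $H$, we may therefore assume that $\tau=\tau_0$ on $B$ and that $\tau(V)\subset E(Z)$.

\medskip
\emph{Realizing the handles.} Start with the disjoint union of the covers of $M$ corresponding to the components of $H$. It contains $H$, and its compactification is $H\times I$. By Lemma \ref{one-handle}, we can realize $U$ as the compactification of a convex cocompact cover containing $H$. The induced map $\nu':U\to M$ differs from $\nu$ by inserting loops in $[\Gamma_A,\Gamma_A]$ into the $1$-handles. In particular, we may identify $\nu'^*\wt M$ with $\nu^*\wt M$ over $U$.

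Let $c$ be the attaching curve of a $2$-handle. Since $\nu(c)$ is null-homotopic, $\nu'(c)$ lies in $[\Gamma_A,\Gamma_A]$. Since $c$ bounds a disc in $X$, it has the bounding spin structure. So Proposition \ref{two-handle} applies to each attaching curve in turn. We obtain a connected convex cocompact cover with a compact core
\[
W=U\cup\bigsqcup_j(F_j\times I),
\]
where each $F_j$ lifts to $\wt M$. Pinching each $F_j$ to a disc defines a map $b:W\to X$, which is the identity on $U$, takes each $F_j\times I$ to a $2$-handle, and takes $\partial W$ to $\partial B$.

\medskip
\emph{The cover and its structure.} By Lemma \ref{embed}, $W$ embeds in a cover $M_1$ of degree divisible by $p$. Extend $b$ over $M_1$ by mapping the complement of $W$ into $B$. The two homomorphisms $\varphi$ and $\varphi\nu_*b_*$ from $\pi_1M_1$ to $A$ agree on $\pi_1W$. Let $M_2\to M_1$ be the finite cover corresponding to the subgroup on which they agree. Then $W$ lifts to $M_2$; fix this lift. The composite $M_2\to M_1\to X$, which we still call $b$, is covered by an equivariant map of $A$-bundles that extends our identification over $U$.

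Give $M_2|H$ the $Y$-structure which, as an equivariant map, is $\tau\circ b$ on $W|H$ and $\tau_0\circ b$ outside $W$. The two definitions agree on $\partial W$, because $b(\partial W)\subset B$. Let $M''$ be the splice of $M'$ and $M_2$ along $H$. It is connected, since $M_2|H$ is, and its degree is congruent to $\deg M'$. The $Y$-structures on $M'|H$ and $M_2|H$ match along the boundary, and so define one on $M''$.

\medskip
\emph{The bordism class.} We must show that $M''$ and $M^\sharp$ have the same image in $\Omega_3(E(Y),E(Z))$. Both contain the spin manifold $(M'|H)\cup(U|H)$, and in both its complement maps into $E(Z)$. The two maps on this common part differ only in that $\nu'$ replaces $\nu$ on the $1$-handles.

Consider one such handle $D^2\times I$, lifted to $\wt M\times\wt Y$. We may assume that $\nu$ and $\nu'$ differ only on a segment $D^2\times I_0$, on which the map to $\wt Y$ does not depend on the second coordinate, $\nu$ is constant, and $\nu'$ runs along a null-homologous loop $\alpha$ in $\wt M$. The difference of the two relative classes is then represented by the product of $\alpha$ with a map $(D^2,\partial D^2)\to(\wt Y,\wt Z)$. The circle parametrizing $\alpha$ is the double of $I_0$, so it has the bounding spin structure. Thus $\alpha$ is zero in $\Omega_1(\wt M)$, and the difference vanishes.
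\end{proof}

\subsection{Proof of Theorem \ref{domination}}

By goodness, we may enlarge the finite quotient $A$ so that the image $[M]_A$ of the fundamental class in $H_3(A;\F_p)$ is non-zero. This persists in covers of degree prime to $p$. It also makes the condition on the degree of $g$ automatic, since
\begin{equation}\label{degrees}
\deg q\cdot[M]_A=\deg g\cdot[N]_A .
\end{equation}

We make three further reductions. First, replace $M$ by the cover of Proposition \ref{surface}, and $N$ by a component of its pullback that has degree prime to $p$ over the new $M$. Second, replace $N$ by a hyperbolic manifold that maps to it with degree one \cite{BW}. Third, replace $M$ by the cover corresponding to $f_*\pi_1N$, whose degree divides $\deg f$, and $A$ by the image of its fundamental group.

Thus $N$ is aspherical, $\wt N=f^*\wt M$ is connected, and $M$ contains a two-sided quasi-Fuchsian surface $\Sigma$ that lifts to $\wt M$. We need a connected cover of degree prime to $p$ with an $N$-structure.

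By \cite[Theorem 1.2]{Wal}, $M$ has a hierarchy
\[
R_0=M,\qquad R_{k+1}=R_k|D_k\quad(0\leq k<n),
\]
in which $D_0=\Sigma$, every later $D_k$ is a connected, two-sided, incompressible surface with non-empty boundary, and $R_n$ is a union of balls. Let $Y_k$ be obtained from $R_k\sqcup N$ by joining the centre of each of these balls to a base point of $N$ by an edge. Each $Y_k$ is connected and aspherical, and $Y_{k+1}=Y_k|D_k$. Extend $\wt M\sqcup\wt N$ to a principal $A$-bundle over $Y_0$, and pull it back to every $Y_k$. We prove the following statement by induction on $k$.

\medskip
\noindent$(*_k)$\quad\emph{Some connected cover $M_k$ of $M$, of degree prime to $p$, has a $Y_k$-structure whose class is small.}
\medskip

Since $Y_n$ deformation retracts to $N$, the statement $(*_n)$ proves the theorem.

\medskip
\emph{The base of the induction.} Let $m=|\deg f|$. The cokernel of $f_*:\Omega_3(N)\to\Omega_3(M)$ is killed by $m^3$. Indeed, in the Atiyah--Hirzebruch spectral sequence of a closed, oriented $3$-manifold, the terms of total degree three are $H_3(-;\Z)$, $H_2(-;\Z/2)$ and $H_1(-;\Z/2)$. They consist of permanent cycles, because the manifold is spin and the base point splits off. By Poincar\'e duality, the cokernel of $f_*$ on each of them is killed by $m$. So there is a closed spin manifold $N'$ with a map to $N$ such that $f_*[N']=m^3[M]$.

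Let $M'$ consist of $m^3$ copies of $M$, let $H$ be the union of the copies of $\Sigma$, and let $C=(H\times I)\sqcup(-N')$. Then $M^\sharp=M'\sqcup(-N')$ maps to $M$ and is zero in $\Omega_3(M)$. Compose this map with the diagonal $M\to E(M)\subset E(Y_0)$ to define $\tau$. The manifold $X=(H\times S^1)\sqcup(-N')$ has an $N$-structure. On $H\times S^1$ this is because the $A$-bundle is trivial, and on $N'$ it is given by the map to $N$. Now Proposition \ref{block} gives $(*_0)$.

\medskip
\emph{The inductive step.} Assume $(*_k)$, write $D=D_k$, and let $s:M_k\to Y_k$ be the underlying map. Since the class is small, $s_*[M_k]=e[N]$ in $H_3(Y_k;\Z)$ for some integer $e$. As in \eqref{degrees}, $e$ is prime to $p$. So the composite of $s$ with the map $Y_k\to N$ that collapses $R_k$ and the edges has non-zero degree. In particular, the image of $\pi_1M_k$ in $\pi_1N$ has finite index, and is not virtually cyclic.

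After a homotopy, $s$ is transverse to $D$ and every component of $H=s^{-1}(D)$ is incompressible and not a sphere \cite[Lemma 6.5]{Hem}. The fundamental group of each component dies in $\pi_1N$, so it cannot be normal in $\pi_1M_k$ with virtually cyclic quotient. Hence the components of $H$ are quasi-Fuchsian. Cutting along $H$ gives a $Y_{k+1}$-structure on $M_k|H$.

Let $Z$ be the union of $N$ and the $1$-skeleton of $Y_k$, which we may take to cross $D$ transversally in finitely many points. There is a spin bordism $\mathcal B$, in $E(Y_k)$, from $M_k$ to a closed manifold $B$ in $E(Z)$. Make it transverse to $D$, keeping it fixed on $M_k$ and keeping $B$ in $E(Z)$. The preimage $C_0\subset\mathcal B$ of $D$ is a spin bordism in $E(D)$ from $H$ to a surface $B_0\subset B$, and $B_0$ lies over the finite set $D\cap Z$. Let $C_0^+$ and $C_0^-$ be two copies of $C_0$, mapped to $E(Y_{k+1})$ through the two copies of $D$ in $Y_{k+1}$. Then $\mathcal B|C_0$ is a bordism, relative to the boundary, from
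\[
(M_k|H)\cup C_0^+\cup C_0^-\quad\text{to}\quad B|B_0 .
\]

For each point of $\wt D\cap\wt Z$, choose a path joining its two copies in the connected space $\wt Y_{k+1}$, and make these choices equivariantly. They define a map $B_0\times I\to E(Y_{k+1})$, whose projection to $M$ is constant along $I$. Put
\[
C=C_0^+\cup(B_0\times I)\cup C_0^- .
\]
Then $(M_k|H)\cup C$ is bordant to $(B|B_0)\cup(B_0\times I)$. The latter lies over the union of $N$ and a graph, so the class of $(M_k|H)\cup C$ is small.

It remains to find an $N$-structure on the manifold $X$ obtained by closing up $C$. Its map to $M$ factors through the folding map $X\to C_0$, so $X$ has a $D$-structure. There is an equivariant map $\wt D\to\wt N$. For $k=0$ this is because the bundle over $\Sigma$ is trivial, and for $k\geq1$ it is because $D$ is homotopy equivalent to a graph and $\wt N$ is connected. Composing gives the $N$-structure.

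If $H$ is non-empty, Proposition \ref{block} now gives $(*_{k+1})$. If $H$ is empty, replace it by a component of the preimage of $\Sigma$ in $M_k$, and add the product $H\times I$ to $C$. This does not change $M^\sharp$. The new component $H\times S^1$ of $X$ has a trivial $A$-bundle, so Proposition \ref{block} again applies. \qed

\section{Sylow subgroups of profinite completions of 3-manifold groups}

\subsection{Generic towers}

For a finitely generated group $G$, put $\Phi^0G=G$ and $\Phi^{k+1}G=[\Phi^kG,\Phi^kG](\Phi^kG)^p$. These subgroups are preserved by homomorphisms. The quotients $G/\Phi^k=G/\Phi^kG$ are finite $p$-groups, and every finite $p$-quotient of $G$ factors through one of them.

\begin{definition}\label{generic}
A \emph{tower} is a sequence $N_1\leftarrow N_2\leftarrow\cdots$ of closed, connected, oriented $3$-manifolds and pointed maps of degree prime to $p$. Its \emph{group} is the pro-$p$ group $\varprojlim_{i,k}\pi_1N_i/\Phi^k$.

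The tower is \emph{generic} if the following holds for all $i$ and $k$, and for every pointed map $f:N\to N_i$ of degree prime to $p$ from a closed, connected, oriented $3$-manifold. There are $j>i$ and a pointed map $g:N_j\to N$ of degree prime to $p$ such that $fg$ and the map $N_j\to N_i$ of the tower induce the same homomorphism $\pi_1N_j\to\pi_1N_i/\Phi^k$.
\end{definition}

\begin{theorem}\label{unique}
Any two generic towers have isomorphic groups.
\end{theorem}

\begin{proof}
Let $(N_i)$ and $(N_j^*)$ be generic, and put $i_1=1$. Apply the definition to the pinching map $N_1\#N_1^*\to N_1^*$, and then pinch onto $N_1$. This gives a map $h_1:N^*_{j_1}\to N_{i_1}$ of degree prime to $p$.

Suppose that $h_k:N^*_{j_k}\to N_{i_k}$ has been constructed. Since the first tower is generic, there is $g_k:N_{i_{k+1}}\to N^*_{j_k}$ such that $h_kg_k$ agrees with the map of the first tower modulo $\Phi^k$. Since the second is generic, there is $h_{k+1}:N^*_{j_{k+1}}\to N_{i_{k+1}}$ such that $g_kh_{k+1}$ agrees with the map of the second tower modulo $\Phi^k$. All these maps have degree prime to $p$.

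Put $G_k=\pi_1N_{i_k}/\Phi^k$ and $G_k^*=\pi_1N^*_{j_k}/\Phi^k$. We obtain a sequence of finite groups
\[
G_1\xleftarrow{\,h_1\,}G_1^*\xleftarrow{\,g_1\,}G_2\xleftarrow{\,h_2\,}G_2^*\xleftarrow{\,g_2\,}\cdots
\]
in which the composite of any two consecutive arrows is induced by the relevant tower. Its inverse limit is therefore the group of both towers.
\end{proof}

\subsection{Hyperbolic manifolds}

Let $M=\Hyp^3/\Gamma$ be closed and oriented, and let $P$ be a Sylow $p$-subgroup of $\wh\Gamma$. Choose open normal subgroups $\wh\Gamma=O_1\geq O_2\geq\cdots$ with trivial intersection, and put $\Gamma_i=\Gamma\cap PO_i$ and $M_i=\Hyp^3/\Gamma_i$. The covering maps between the $M_i$ have degree prime to $p$.

\begin{theorem}\label{sylow}
The tower $(M_i)$ is generic, and its group is $P$.
\end{theorem}

\begin{proof}
Since $P$ is a Sylow subgroup of $\wh\Gamma_i=PO_i$, it maps onto every $\Gamma_i/\Phi^k$. Conversely, each quotient $P/(P\cap O_i)=PO_i/O_i$ is a finite $p$-quotient of $\Gamma_i$. So the group of the tower is $P$.

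Given $i$, $k$ and $f:N\to M_i$, apply Theorem \ref{domination} with $A=\Gamma_i/\Phi^k$. We obtain a subgroup $\Gamma'\leq\Gamma_i$ of index prime to $p$ and a map $\Hyp^3/\Gamma'\to N$. By Sylow's theorem, after conjugating $\Gamma'$ in $\Gamma_i$ we may assume that $P\leq\wh{\Gamma'}$. Then $\Gamma_j\leq\Gamma'$ for large $j$, and we let $g$ be the composite $M_j\to\Hyp^3/\Gamma'\to N$. The two homomorphisms $\Gamma_j\to A$ agree up to conjugation. The image of $\pi_1N$ in $A$ has index prime to $p$, so it is all of $A$. Hence a free homotopy makes $g$ pointed and the two homomorphisms equal.
\end{proof}

We define $\U_p$ to be the group of a generic tower. By Theorems \ref{unique} and \ref{sylow}, it is well defined, and it is isomorphic to the Sylow $p$-subgroups of $\wh{\pi_1M}$ for every closed, orientable, hyperbolic $M$.

\begin{proof}[Proof of Corollary \ref{consequences}]
Part (i) holds because every pro-$p$ subgroup lies in a Sylow subgroup.

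For (ii), let $V$ be open in $P$, and choose $i$ with $P\cap O_i\leq V$. Then $V$ is a Sylow subgroup of $VO_i$, which is the completion of the fundamental group of a finite cover of $M$.

For (iii), goodness shows that a class $u\in H^2(M;\F_p)$ is pulled back from a finite quotient $A$. Represent its Poincar\'e dual by a knot. Form $N$ by replacing a neighbourhood $D^2\times S^1$ of the knot by $T\times S^1$, where $T$ is a one-holed torus. Pinching $T$ to $D^2$ gives a map $f:N\to M$ of degree one. The class $f^*u$ is dual to $\{\mathrm{pt}\}\times S^1$, which is the transverse intersection of two tori in $T\times S^1$. So $f^*u=x\cup y$ with $x,y\in H^1(N;\F_p)$. With $q$ and $g$ as in Theorem \ref{domination}, we have $q^*u=g^*f^*u=g^*x\cup g^*y$.
\end{proof}

\subsection{Non-hyperbolic manifolds}

It remains to prove the converse in Theorem \ref{main}. By goodness,
\[
H^3(\U_p;\F_p)=\varinjlim H^3(M_i;\F_p)=\F_p .
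\]
Suppose that $N$ is closed and orientable, and that the Sylow $p$-subgroups of $\wh{\pi_1N}$ are isomorphic to $\U_p$. By Corollary \ref{consequences}(ii), the same holds for every finite cover of $N$. In particular $\pi_1N$ is not virtually free, so $N$ has an aspherical prime summand.

If $N$ is not itself aspherical, then some finite cover $N'$ has at least two aspherical summands. Since $3$-manifold groups are good \cite{AFW}, $H^3(\wh{\pi_1N'};\F_p)$ has dimension at least two. But restriction to a Sylow subgroup is injective, which is a contradiction. So $N$ is aspherical.

If $N$ were not hyperbolic, then $\wh{\pi_1N}$ would contain $\wh\Z^2$ \cite[Theorem A]{WZa}, and so $\U_p$ would contain $\Z_p^2$. This is impossible, since the finitely generated closed subgroups of $\U_p$ are free pro-$p$ \cite[Theorem F]{WZa}. The proof of Theorem \ref{main} is complete.

\end{document}
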